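# Density of linearizable actions of $\mathbb Z^d$ on the circle in every class of differentiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that commuting $C^r$ diffeomorphisms of the circle, $r\ge 2$, one of which has an irrational rotation number, are $C^r$-limits of diffeomorphisms which are simultaneously smoothly conjugate to rotations. No arithmetic condition is needed and no derivative is lost. Such an action is therefore never $C^r$-structurally stable, which answers a question of Rosenberg. In class $C^1$ we answer the two questions of Bonatti and Guelman on the density of conjugacy classes.

## 1. Introduction

By Denjoy's theorem, a $C^2$ diffeomorphism of the circle with irrational rotation number is topologically conjugate to a rotation. The same homeomorphism turns everything that commutes with it into a rotation. For smooth maps, Diophantine conditions make this conjugacy smooth: see Herman [He] and Yoccoz [Yo1] for one map, and Moser [Mo] and Fayad and Khanin [FKh] for commuting maps. Without such conditions the conjugacy may be singular, and one asks instead whether the linearizable actions are dense.

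For several commuting maps, it is already difficult to produce a perturbation which is not a conjugacy. The rotation number of one map can be changed by composing it with a small rotation, but this destroys the commutation. This difficulty lies behind an old question of Rosenberg, which motivates the work of Bonatti and Guelman [BG] and is recalled as open in [Na]:

*Can an action of $\mathbb Z^2$ on the circle be $C^r$-structurally stable?*

As in [BG], we consider this question for irrational rotation numbers.

All maps preserve the orientation, and $r$ is a positive integer or $\infty$. Let $\alpha\in(\mathbb R/\mathbb Z)^d$ have at least one irrational coordinate. We denote by $F^r_\alpha$ the space of $d$-tuples $\mathbf f=(f_1,\dots,f_d)$ of commuting $C^r$ diffeomorphisms of $S^1=\mathbb R/\mathbb Z$ with rotation numbers $\alpha_1,\dots,\alpha_d$. It carries the $C^r$ topology. We write $R_\alpha$ for the $d$-tuple of rotations, and $\mathcal C^s(\mathbf f)=\{h\mathbf fh^{-1}: h\in \mathrm{Diff}^s_+(S^1)\}$. Our main result is:

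**Theorem 1.1.** *For every $d\geq1$, every $\alpha$ as above and every $2\le r\le\infty$, the class $\mathcal C^\infty(R_\alpha)$ is dense in $F^r_\alpha$ for the $C^r$ topology.*

The following cases were known.

- For $d=1$ and $r=\infty$ this is a theorem of Yoccoz [Yo2]. Finite $r$ follows, because Herman [He] showed that $F^\infty_\alpha$ is then dense in $F^r_\alpha$.
- For $d\ge2$ and $r=\infty$, the simultaneously Diophantine case follows from [FKh]. Benhenda [Be] proved the result for pairs when one rotation number belongs to a certain residual set.

The general case is raised in [BE] for $r=\infty$ and in [EN, Question 3] for $r=2$. For $d\ge2$, finite differentiability does not reduce to the smooth case, since the usual smoothing of the generators also destroys the commutation. The density of smooth actions in $F^r_\alpha$ is part of our conclusion.

One can also ask for the opposite approximation, that is, whether conjugates of $\mathbf f$ converge to $R_\alpha$. Navas [Na] proved this in class $C^1$, and Avila and Krikorian have announced it in class $C^\infty$ (see [EN]). We make no claim about it for $r\ge 2$.

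In class $C^1$, Bonatti and Guelman proved that for $d=1$ every conjugacy class is dense. They asked whether the approximation can be made along a path, and whether density persists for commuting maps [BG, Questions 1 and 2]. Navas [Na] left open whether the closure of $\mathcal C^1(R_\alpha)$ contains all the free actions in $F^1_\alpha$. We prove:

**Theorem 1.2.** *The following are equivalent:*

1. *$1,\alpha_1,\dots,\alpha_d$ are rationally independent;*
2. *every $C^1$-conjugacy class is dense in $F^1_\alpha$;*
3. *for all $\mathbf f,\mathbf g\in F^1_\alpha$ there is a continuous path $h_t\in\mathrm{Diff}^1_+(S^1)$, $t\in[0,1)$, with $h_0=\mathrm{id}$ and $h_t\mathbf fh_t^{-1}\to\mathbf g$ as $t\to1$.*

**Corollary 1.3.** *Assume that $2\le r\le\infty$, or that $r=1$ and $1,\alpha_1,\dots,\alpha_d$ are rationally independent. Then:*

- *every $\mathbf f\in F^r_\alpha$ is a $C^r$-limit of smooth actions with finite image, so it is not $C^r$-structurally stable;*
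- *$F^r_\alpha$ is connected, and the actions with a dense $C^r$-conjugacy class form a dense $G_\delta$ subset of it.*

Theorem 1.1 also applies to foliations. Tischler [Ti] approximates the foliations defined by closed $1$-forms by fibrations. A $C^2$ foliation without holonomy is in general only topologically conjugate to one defined by a closed form [Sa], so his argument does not give a $C^r$ approximation of it. Below, convergence of foliations means $C^r$ convergence of local defining submersions.

**Corollary 1.4.** *Let $2\le r\le\infty$. Every transversely orientable codimension one $C^r$ foliation without holonomy on a closed connected manifold is a $C^r$-limit of foliations defined by smooth fibrations over the circle.*

### 1.1. Idea of the proof and organization of the paper

A smooth linearization amounts to a smooth invariant density. We look for an almost invariant density $\omega$ which is regular at the scale $\ell(x)$ of a closest return. If its defect of invariance near each point $x$ is small compared with $\ell(x)^{r-1}$, then a $C^r$-small perturbation makes the action linearizable (Section 2).

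The ratio $\max\ell/\min\ell$ may be enormous, because a closest return can almost have a fixed point. For one map, it is enough to perturb where $\ell$ is largest. For several maps, we need the estimate at every point.

We therefore never solve a cohomological equation. To pass from one scale to the next, we divide $\omega$ by a finite difference of its primitive, taken along the orbits of the next return. The generators commute with this return, so the new defect is obtained from the old one by a *local* operation: a local average is subtracted from it. Two facts make this work.

- The average reproduces polynomials up to a very small error, even near an almost fixed point. Hence the smooth part of the defect decreases faster than $\ell^{r-1}$.
- The average has one more derivative than the defect. Hence the only rough part is the one the generator had from the start, and uniform continuity controls it.

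Section 2 also treats the Denjoy counterexamples, which is what Theorem 1.2 requires. Section 3 deduces all our results from one technical statement, Theorem 3.1. Section 4 selects the scales, using an argument of Yoccoz [Yo1]. Section 5 builds the densities. The finite difference used there is a version of the classical truncated logarithm of a diffeomorphism close to the identity.

## 2. Geometry of almost invariant densities

This section gives two ways of approximating an action by conjugates of rotations. The first is for $r\geq2$ and the second for $r=1$.

We denote by $\Gamma$ the group of all lifts to $\mathbb R$ of the elements of the group generated by $\mathbf f$. We write $\rho(\gamma)$ for the translation number of $\gamma\in\Gamma$, and $T_a(x)=x+a$. We fix lifts of $f_1,\dots,f_d$ and call them the *generators*.

### 2.1. Scales, adapted densities and defect

Here, and in Sections 2.2, 4 and 5, we assume $2\le r<\infty$. The constants $C$ and those implied by $O(\cdot)$ depend only on $r$ and on the generators. By Denjoy's theorem there is an increasing homeomorphism $\phi$ of $\mathbb R$ with
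$$\gamma\circ\phi=\phi\circ T_{\rho(\gamma)}\qquad\text{for all }\gamma\in\Gamma .$$
In particular $\Gamma$ is abelian, and $\rho(\gamma)\le\rho(\gamma')$ implies $\gamma\le\gamma'$.

**Definition 2.1.** A *scale* is an element $U\in\Gamma$ whose displacement $\ell=U-\mathrm{id}$ satisfies $0<\ell\le1$ and $|D\ell|\le\frac12$.

For a generator $\gamma$ one has $\ell\circ\gamma=\gamma\circ U-\gamma$. Therefore
$$C^{-1}\ell\le\ell\circ\gamma\le C\ell. \tag{1}$$

**Definition 2.2.** A *density* is a positive $1$-periodic function $\omega$ of class $C^r$. It is *regular* at the scale $U$ if
$$|D^j\log\omega|\le\ell^{-j}\qquad(1\le j\le r).$$
It is *adapted* to $U$ if moreover $\frac12\le\ell\omega\le2$. Its *defect* for a generator $\gamma$ is the $C^{r-1}$ function
$$\eta=\log D\gamma+\log\omega\circ\gamma-\log\omega .$$
We denote by $\varepsilon(\omega,U)$ the least $\varepsilon$ such that, for every generator and at every point,
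$$|D^j\eta|\le\varepsilon\,\ell^{\,r-1-j}\qquad(0\le j\le r-1).$$

**Proposition 2.3.** *Let $\omega$ be adapted to $U$, with $\varepsilon=\varepsilon(\omega,U)\le1$. Then there is a lift $h$ of a $C^{r+1}$ circle diffeomorphism such that, for every generator $\gamma$,*
$$\|hT_{\rho(\gamma)}h^{-1}-\gamma\|_{C^r}\le C\varepsilon .$$

### 2.2. Smoothing the topological conjugacy: proof of Proposition 2.3

Let $Y$ be a primitive of $\omega$. We use $y=Y(x)$ as a coordinate, and put $\sigma=\ell\circ Y^{-1}$. Since $\omega$ is adapted,
$$|D\log\sigma|\le1,\qquad |D^jY|\le C\ell^{-j},\qquad |D^jY^{-1}|\le C\sigma\qquad(1\le j\le r+1). \tag{2}$$
In particular, $\sigma$ varies by a bounded factor on any interval of bounded length.

For a generator $\gamma$, write $\tilde\gamma=Y\gamma Y^{-1}=\mathrm{id}+c$. Then $Dc=e^\eta\circ Y^{-1}-1$, so
$$|D^jc|\le C\varepsilon\sigma^{r-1}\qquad(1\le j\le r). \tag{3}$$

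Put $\tau=\rho(U)$ and $\Phi(s)=Y(\phi(\tau s))$. For $x=\phi(\tau s)$ we have
$$\Phi(s+1)-\Phi(s)=\int_x^{U(x)}\omega\in[\tfrac13,4].$$
Fix a smooth function $\kappa\ge0$ of integral $1$, supported in $[-2,2]$ and positive on $[-1,1]$. Let $H=\kappa*\Phi$. The formula $DH=\kappa*d\Phi$ shows that $H$ is a smooth diffeomorphism with
$$DH\ge C^{-1},\qquad |D^jH|\le C\quad(1\le j\le r),\qquad |H-\Phi|\le C.$$

With $a=\rho(\gamma)/\tau$ we have $\Phi(s+a)=\tilde\gamma(\Phi(s))$. Hence
$$e(s):=H(s+a)-\tilde\gamma(H(s))=\kappa*(c\circ\Phi)(s)-c(H(s)).$$
The right-hand side does not change when a constant is subtracted from $c$. To estimate it at a point $s_0$, subtract $c(H(s_0))$. In the first term, put all the derivatives on $\kappa$. In the second, use the chain rule. By (3), the function $\hat e=e\circ H^{-1}$ satisfies
$$|D^j\hat e|\le C\varepsilon\sigma^{r-1}\qquad(0\le j\le r).$$

Define $h(t)=Y^{-1}(H(t/\tau))$. This is a $C^{r+1}$ diffeomorphism commuting with $T_1$. For $y=Y(x)$,
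$$hT_{\rho(\gamma)}h^{-1}(x)-\gamma(x)=\hat e(y)\int_0^1DY^{-1}\big(\tilde\gamma(y)+\theta\hat e(y)\big)\,d\theta .$$
By (1), (2) and (3), the $y$-derivatives of order $0,\dots,r$ of the right-hand side are bounded by $C\varepsilon\sigma^r$. By (2), its $j$-th derivative in $x$ is then bounded by $C\varepsilon\ell^{r-j}\le C\varepsilon$. $\square$

### 2.3. Opening the wandering intervals of Denjoy counterexamples

In class $C^1$ a convolution is enough, provided that we first make room for the wandering intervals.

**Proposition 2.4.** *Assume that $1,\alpha_1,\dots,\alpha_d$ are rationally independent, and let $\mathbf f\in F^1_\alpha$. There is a continuous path $h_\theta\in\mathrm{Diff}^1_+(S^1)$, $\theta\in(0,1]$, such that $h_\theta R_\alpha h_\theta^{-1}\to\mathbf f$ as $\theta\to0$.*

**Proof.** The action has an invariant probability measure, without atoms. Its distribution function is a continuous non-decreasing map $P:\mathbb R\to\mathbb R$ with $P\circ\gamma=P+\rho(\gamma)$ for $\gamma\in\Gamma$. Call *gaps* the fibres of $P$ which are not points. By independence, $\Gamma$ permutes the gaps freely. So there is a $\Gamma$-invariant function $\psi:\mathbb R\to[0,1]$ which vanishes outside the gaps and is an increasing $C^1$ diffeomorphism from each gap onto $[0,1]$.

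For $\theta,t\in(0,1]$ put $k=P+t\psi$. Let $G(u)=\frac12\int_{-\infty}^ue^{-|v|}dv$, and
$$h(x)=\int_{\mathbb R}\Big[G\Big(\frac{x-k(z)}{\theta t}\Big)-\mathbf 1_{z<0}\Big]dz .$$
This is a lift of a $C^1$ circle diffeomorphism, and it depends continuously on $(\theta,t)$. Its derivative is $(2\theta t)^{-1}\int W_x(z)\,dz$, where $W_x(z)=e^{-|x-k(z)|/\theta t}$.

Let $\mu_x$ be the probability measure proportional to $W_x(z)\,dz$. Since $k\circ\gamma=k+\rho(\gamma)$, a change of variable gives
$$D(hT_{\rho(\gamma)}h^{-1})(h(x))=\int D\gamma\,d\mu_x. \tag{4}$$
We must show that $\mu_x$ concentrates near $h(x)$. Set
$$E(\theta,t)=\sup_x\int\min(1,|z-h(x)|)\,d\mu_x(z).$$

**Claim.** *There is a non-decreasing function $E_0$, tending to $0$ at $0$, such that $\limsup E(\theta_n,t_n)\le E_0(\theta)$ whenever $\theta_n\to\theta>0$ and $t_n\to0$.*

**Proof of the claim.** Consider points $x_n$. By periodicity and extraction, we may assume that $x_n\to y$ and $(x_n-y)/t_n\to s\in[-\infty,+\infty]$. Write $J=P^{-1}(y)=[z_-,z_+]$. By dominated convergence, $h(x_n)$ tends to
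$$z_1=z_-+\int_JG\big((s-\psi(z))/\theta\big)\,dz\in J.$$

Outside a given neighbourhood of $J$ we have $|P-y|\geq3\delta$ for some $\delta>0$. The integral of $W_{x_n}$ over that set is at most a constant times $e^{-2\delta/\theta_nt_n}$. Its total integral is at least a constant times $e^{-\delta/\theta_nt_n}$. So every weak limit $\mu$ of $\mu_{x_n}$ is a probability measure on $J$. This settles the case where $J$ is a point.

If $J$ is a gap, let $z_0$ be the point of $J$ at which $\psi$ is closest to $s$. Conditioned on $J$, the measures $\mu_{x_n}$ tend to the probability $Q$ on $J$ proportional to $e^{-|\psi(z)-\psi(z_0)|/\theta}dz$.

Suppose $s<+\infty$. For $z>z_+$ we have $k(z)-y\ge P(z)-y>0$. Hence
$$W_{x_n}(z)\le C'e^{-(P(z)-y)/\theta_nt_n}\min_JW_{x_n},$$
with $C'$ independent of $n$ and $z$. It follows that $\mu_{x_n}(z_+,+\infty)\to0$. Symmetrically, $\mu_{x_n}(-\infty,z_-)\to0$ if $s>-\infty$. In every case, $\mu$ is a convex combination of $Q$ and of the Dirac mass at $z_0$.

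Finally, since $\psi|_J$ is a diffeomorphism,
$$\int|z-z_0|\,dQ+|z_1-z_0|\le\min(2|J|,\,C_J\theta),$$
where $C_J$ depends only on $J$ modulo $1$. Let $E_0(\theta)$ be the supremum of this bound over the gaps, or $0$ if there is no gap. It tends to $0$ with $\theta$, because only finitely many gaps modulo $1$ are longer than a given positive number. $\square$

By the claim and compactness, for each $m\geq1$ there is $t_m>0$ such that $E(\theta,t)\le E_0(1/m)+1/m$ for $\theta\in[\frac1{m+1},\frac1m]$ and $t\le t_m$. We can therefore choose a continuous positive function $t(\theta)$ with $E(\theta,t(\theta))\to0$. Let $h_\theta$ be the corresponding diffeomorphism.

By (4), the derivative of $h_\theta T_{\rho(\gamma)}h_\theta^{-1}$ tends uniformly to $D\gamma$. So every accumulation point of these maps has the form $\gamma+b$, with translation number $\rho(\gamma)$. For a generator, $\rho(\gamma)$ is irrational, and this forces $b=0$. $\square$

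## 3. Proof of the main results

We now prove the results of the introduction, assuming the following statement. Its proof occupies Sections 4 and 5.

### 3.1. Densities with small defect

**Theorem 3.1.** *Let $2\le r<\infty$ and $\mathbf f\in F^r_\alpha$. There are scales $U_n$ and densities $\omega_n$ adapted to $U_n$, $n\geq 1$, such that $\varepsilon(\omega_n,U_n)\to0$.*

### 3.2. Proof of Theorem 1.1

For finite $r$, Theorem 3.1 and Proposition 2.3 give $C^{r+1}$ diffeomorphisms $h_n$ with $h_nR_\alpha h_n^{-1}\to\mathbf f$ in the $C^r$ topology. Conjugation is continuous in $\mathrm{Diff}^r_+(S^1)$, so each $h_n$ can be replaced by a close enough smooth diffeomorphism. For $r=\infty$, apply this to every finite $r$. $\square$

### 3.3. Proof of Theorem 1.2

Assume (1). Navas [Na, §II] gives a continuous path $k_s\in\mathrm{Diff}^1_+(S^1)$, $s\in[0,1)$, with $k_s\mathbf fk_s^{-1}\to R_\alpha$. Proposition 2.4 gives a path $h_\theta$ with $h_\theta R_\alpha h_\theta^{-1}\to\mathbf g$.

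As $s\to1$, the conjugate of $\mathbf f$ by $h_\theta k_s$ tends to $h_\theta R_\alpha h_\theta^{-1}$, uniformly for $\theta$ in compact subsets of $(0,1]$. So there is a continuous function $s(\theta)$ such that the conjugates of $\mathbf f$ by $h_\theta k_{s(\theta)}$ tend to $\mathbf g$. Joining the identity to the starting point of this path gives (3). Clearly (3) implies (2).

Suppose that (1) fails, so that $n\cdot\alpha=0$ in $\mathbb R/\mathbb Z$ for some $n\in\mathbb Z^d\setminus\{0\}$. Then $n$ acts trivially for every action in the closure of $\mathcal C^1(R_\alpha)$.

Blow up one orbit of $R_\alpha$, and identify the interior of each inserted interval with $\mathbb R$. Let $m\in\mathbb Z^d$ map each of these intervals to its image by the translation of length $m\cdot n$. In the resulting action by homeomorphisms, $n$ acts nontrivially. By [KMST, Corollary 1.2], every action of $\mathbb Z^d$ by circle homeomorphisms has a blow-up of class $C^1$. This blow-up belongs to $F^1_\alpha$, and $n$ still acts nontrivially in it. Thus (2) fails. $\square$

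### 3.4. Proofs of the corollaries

**Proof of Corollary 1.3.** By Theorems 1.1 and 1.2, $\mathcal C^\infty(R_\alpha)$ is dense in $F^r_\alpha$. Each $hR_\alpha h^{-1}$ is a limit of actions $hR_\beta h^{-1}$ with $\beta$ rational. This gives the first item.

The dense set $\mathcal C^\infty(R_\alpha)$ is connected, hence so is $F^r_\alpha$. For a nonempty open set $O\subset F^r_\alpha$, the actions whose class meets $O$ form an open set containing $\mathcal C^\infty(R_\alpha)$. Intersect these sets over a countable basis of open sets. $\square$

**Proof of Corollary 1.4.** Let $M$ be the manifold. By the theorems of Novikov and Sacksteder (see [HH, Chapter VIII]), the lifted foliation of $\widetilde M$ is defined by a $C^r$ submersion $\mathcal D:\widetilde M\to\mathbb R$. This map is equivariant for a homomorphism $\pi_1(M)\to\mathrm{Diff}^r_+(\mathbb R)$ whose image $\Gamma$ acts freely. By Hölder's theorem, $\Gamma$ is a free abelian group which embeds in $\mathbb R$ as an ordered group. It is nontrivial because $M$ is compact.

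After a $C^r$ change of coordinate, one element of a basis of $\Gamma$ is $T_1$. If $\Gamma$ is cyclic, $\mathcal D$ induces a $C^r$ fibration $M\to S^1$, and we approximate it by smooth ones. Otherwise the other basis elements are lifts of commuting circle diffeomorphisms with irrational rotation numbers. By Corollary 1.3, the homomorphism is then a $C^r$-limit of homomorphisms with values in groups $h\langle T_{1/q}\rangle h^{-1}$, with $h$ smooth.

We now apply the Ehresmann–Thurston principle [Th, §5.1]. A homomorphism close enough to the initial one admits an equivariant map $\mathcal D'$ which is $C^r$-close to $\mathcal D$ on a given compact set. (One modifies $\mathcal D$ with bump functions, successively over the members of a finite cover of $M$.) Then $\mathcal D'$ is a submersion, and $h^{-1}\circ\mathcal D'$ induces a $C^r$ fibration $M\to\mathbb R/\frac1q\mathbb Z$. Approximating it by a smooth one ends the proof. $\square$

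## 4. Characteristic scales

We need a sequence of scales, each much smaller than the preceding one but still regular when seen from it. No lower bound on the ratio of two successive scales will be required.

**Proposition 4.1.** *For every $\lambda\in(0,1)$ there are scales $U_n$, $n\ge0$, whose displacements $\ell_n$ satisfy*
$$\ell_{n+1}\le\lambda\ell_n\qquad\text{and}\qquad|D^jU_{n+1}|\le\ell_n^{\,1-j}\quad(2\le j\le r).$$

### 4.1. Derivatives of the closest returns

Let $g$ be a generator with irrational translation number, and let $p_k/q_k$ be the convergents of $\rho(g)$. Put $\beta_k=|q_k\rho(g)-p_k|$. Let $g_k=(T_{-p_k}g^{q_k})^{\pm1}$, with the sign chosen so that $\rho(g_k)=\beta_k$. The displacement $m_k=g_k-\mathrm{id}$ is positive and tends uniformly to $0$.

The next lemma is essentially known. Its first assertion goes back to Herman [He], and for $r\ge3$ the lemma follows from [Yo1]. We reproduce Yoccoz's argument, modified so that it also applies to $r=2$.

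**Lemma 4.2.** *As $k\to\infty$, the functions $Dg_k-1$ and $m_k^{\,j-1}D^jg_{k+1}$, $2\le j\le r$, tend uniformly to $0$.*

**Proof.** Write $m=m_k$, $q=q_{k+1}$, $M=\max m$ and $I(x)=[x,g_k(x)]$. Let $\mathcal Nu=D\log Du$.

On the circle, the arcs $g^i(I(x))$ with $0\le i<q$ have disjoint interiors, and those with $0\le i<2q$ cover the circle. The usual distortion estimate gives
$$\sum_{i<4q}m(g^ix)\le4,\qquad C^{-1}\le Dg^i(x)\,\frac{m(x)}{m(g^ix)}\le C\quad(0\le i\le4q). \tag{5}$$
Denjoy's inequality $|\log Dg_k|\le C$ shows that $m$ varies by a bounded factor on $I(x)$.

*Step 1: $m\,\mathcal Ng^j\to0$, uniformly for $|j|\le2q$.* It suffices to treat $j\geq0$, since we may replace $g$ by $g^{-1}$. Given $\delta\in(0,1)$, choose a smooth periodic function $b$ with $|b-\mathcal Ng|\le\delta$. For $j\le4q$, put
$$\Delta_i=(b\circ g^i)\,Dg^i,\qquad B_j=\sum_{i<j}\Delta_i.$$
By (5), $\sum|\Delta_i|\le C/m$ and $|\mathcal Ng^j-B_j|\le C\delta/m$. Moreover, $\sum (Dg^i)^2$ and $\sum\Delta_i^2$ are at most $CM/m^2$. Now
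$$DB_j=\sum_{i<j}(Db\circ g^i)(Dg^i)^2+\sum_{i<j}\Delta_i\,\mathcal Ng^i,\qquad \sum_{i<j}\Delta_iB_i=\tfrac12B_j^2-\tfrac12\sum_{i<j}\Delta_i^2 .$$
For $k$ large, it follows that $|DB_j-\frac12B_j^2|\le C\delta/m^2$.

Let $m$ attain its minimum at $x_*$. Evaluating the last inequality at a maximum of $|B_j|$ gives $|B_j|\le C\sqrt\delta/m(x_*)$ everywhere. The same bound then holds for $\mathcal Ng^j$, $j\le4q$.

Any $x$ can be written modulo $1$ as $g^i(x')$, with $x'\in I(x_*)$ and $0\le i<2q$. For $j\le2q$, (5) gives
$$|\mathcal Ng^j(x)|=\frac{|\mathcal Ng^{i+j}(x')-\mathcal Ng^i(x')|}{Dg^i(x')}\le\frac{C\sqrt\delta}{m(x)} .$$

*Step 2: $m^lD^l\log Dg^j\to0$, uniformly for $|j|\le2q$ and $1\le l\le r-1$.* We argue by induction on $l$, again with $j\ge0$. Let $l\ge2$. The induction hypothesis and (5) give
$$m(x)^p|D^pg^i(x)|\le o(1)\,m(g^ix)\qquad(2\le p\le l).$$
By the chain rule,
$$m(x)^l\,|D^l(\log Dg\circ g^i)(x)|\le C\,(o(1)+M)\,m(g^ix).$$
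We sum over $i<j$ and use (5).

*Step 3.* The function $\log Dg_k$ vanishes at some point $x_1$. By Step 1 it is $o(1)$ on $I(x_1)$. For $x'\in I(x_1)$ and $0\le i<2q$, commutation and Step 1 give
$$\log Dg_k(g^ix')=\log Dg_k(x')+\log Dg^i(g_kx')-\log Dg^i(x')=o(1).$$
So $Dg_k\to1$ uniformly. The remaining assertion follows from Step 2 with $j=\pm q_{k+1}$. $\square$

### 4.2. Proof of Proposition 4.1

Fix an integer $N\ge2/\lambda$. By Lemma 4.2 there is $k_0$ such that, for all $k\ge k_0$, the map $g_k$ is a scale and
$$\tfrac N2\,m_k\le g_k^N-\mathrm{id}\le2N\,m_k,\qquad m_k^{\,j-1}|D^jg_{k+1}|\le(2N)^{1-r}\quad(2\le j\le r).$$
Given $k_n$, let $k_{n+1}$ be the least $k$ with $N\beta_k\le\beta_{k_n}$. Put $U_n=g_{k_n}$.

Since $U_{n+1}^N\le U_n$, we have $\ell_{n+1}\le\frac2N\ell_n\le\lambda\ell_n$. For $k=k_{n+1}-1\geq k_n$, minimality gives $g_k^N\ge U_n$, hence $\ell_n\le2Nm_k$. Therefore
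$$|D^jU_{n+1}|\le(2N)^{1-r}m_k^{\,1-j}\le\ell_n^{\,1-j}.\qquad\square$$

## 5. Successive corrections of the density

In this section we prove Theorem 3.1. We use the scales of Proposition 4.1, for a small $\lambda$ which will be fixed at the end. **All the constants are independent of $\lambda$ and $n$.**

### 5.1. The correction

Put $K=4r$. Choose real numbers $a_0,\dots,a_K$ such that
$$\sum_{j=0}^Ka_j\,p(j)=p'(0)\qquad\text{for every polynomial $p$ of degree at most $K$}.$$
For a function $V$ on $\mathbb R$, define
$$\partial_nV=\sum_{j=0}^Ka_j\,V\circ U_{n+1}^{\,j}.$$
This operator kills the constants. It also commutes with right composition by the elements of $\Gamma$.

Starting from $\omega_0=1$, we set
$$\omega_{n+1}=\frac{\omega_n}{\partial_nY_n},\qquad\text{where }DY_n=\omega_n .$$
The denominator is $1$-periodic and of class $C^r$. We check in Lemma 5.2 that it is positive. We also introduce the linear operator
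$$\Pi_nv=\frac{\partial_nV}{\partial_nY_n},\qquad\text{where }DV=v\,\omega_n .$$
Notice that $\Pi_n1=1$.

Let $\eta_n$ be the defect of $\omega_n$ for a generator $\gamma$. Then $D(Y_n\circ\gamma)=e^{\eta_n}\omega_n$ and $(\partial_nY_n)\circ\gamma=\partial_n(Y_n\circ\gamma)$. This gives the identity on which the proof rests:
$$\eta_{n+1}=\eta_n-\pi_n,\qquad\text{where }\pi_n=\log\Pi_n(e^{\eta_n}). \tag{6}$$

### 5.2. Rescaling at a point

Assume that $\omega_n$ is regular at the scale $U_n$, which is true for $n=0$. Fix $x_0\in\mathbb R$ and write
$$\ell=\ell_n(x_0),\qquad\ell'=\ell_{n+1}(x_0),\qquad\xi=\ell'/\ell\le\lambda .$$
Let $L=2^{K+2}$, and assume $L\lambda\le1$. For $|x-x_0|\le\ell$ we have $\ell/2\le\ell_n(x)\le3\ell/2$. In particular this holds for $|x-x_0|\le L\ell'$.

On the interval $|x-x_0|\le\ell$, the function $\ell_{n+1}$ is positive and its second derivative is at most $2/\ell$. Taylor's formula at $x_0\pm\ell\sqrt\xi$ therefore gives
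$$|D\ell_{n+1}(x_0)|\le2\sqrt\xi. \tag{7}$$
This is what controls the almost fixed points.

We now use the coordinate $z=(x-x_0)/\ell'$. We write $U$, $\partial$ and $\Pi$ for $U_{n+1}$, $\partial_n$ and $\Pi_n$ in this coordinate. Thus $U(0)=1$, and $U^j[-1,1]\subset B:=[-L,L]$ for $0\le j\le K$. We denote by $\|\cdot\|_k$ the $C^k$ norm on $[-1,1]$, and by $\|\cdot\|_{k,B}$ the $C^k$ norm on $B$.

The first lemma says that $\partial$ is almost a derivation.

**Lemma 5.1.** *Let $Z=\partial z$. Then $\|Z-1\|_r\le C\sqrt\xi$, and*
$$\|\partial(z^k)-kz^{k-1}Z\|_r\le C\xi^{r-1}\qquad(1\le k\le2r).$$

**Proof.** On $B$ we have $|D^jU|\le C\xi^{j-1}$ for $2\le j\le r$. Let $U_*$ be the Taylor polynomial of $U$ at $0$, of degree $r-1$. Then $\|U-U_*\|_{r,B}\le C\xi^{r-1}$.

Put $\delta=\sqrt\xi$. By (7), and since $\xi^{l-1}\le\delta^l$ for $l\ge2$,
$$U_*(z)=z+1+\sum_{l=1}^{r-1}b_l\,(\delta z)^l,\qquad\text{with }|b_l|\le C.$$
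As $U_*$ is a polynomial with bounded coefficients, induction on $j$ gives $\|U^j-U_*^j\|_r\le C\xi^{r-1}$ for $j\le K$. So it is enough to prove the lemma with $U_*$ in place of $U$.

Regard $\delta$, $z$ and the $b_l$ as indeterminates, and expand
$$U_*^j(z)=\sum_{i\ge0}\delta^i\,p_i(j).$$
Here $p_0(j)=z+j$, and $p_i(0)=0$ for $i\ge1$. Each $p_i$ is a polynomial in $j$ of degree at most $i+1$. Indeed, by induction on $i$, the difference $p_i(j+1)-p_i(j)$ is the coefficient of $\delta^i$ in $\sum_l b_l\delta^l(U_*^jz)^l$, and this has degree at most $i$ in $j$.

Consequently, modulo $\delta^{2r-2}$, the expression $(U_*^jz)^k$ is a polynomial in $j$ of degree at most $2r-3+k\le K$. On such polynomials, summation against the $a_j$ is differentiation at $j=0$. The chain rule now shows that $\partial(z^k)-kz^{k-1}\partial z$ is divisible by $\delta^{2r-2}=\xi^{r-1}$. The quotient is a fixed polynomial in $\delta$, $z$ and the $b_l$, so it is bounded in $C^r[-1,1]$.

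In the same way, $\partial z-1$ is divisible by $\delta$. $\square$

**Lemma 5.2.** *If $\lambda$ is small enough, then $\omega_{n+1}$ is a density adapted to $U_{n+1}$. Moreover, at every $x_0$,*
$$\|\Pi v\|_r\le C\|v\|_{r-1,B},\qquad\|\Pi(z^k)-z^k\|_r\le C\xi^{r-1}\quad(1\le k\le r-1).$$

**Proof.** Put $w(z)=\omega_n(x_0+\ell'z)/\omega_n(x_0)$. Then $w(0)=1$, and $|D^jw|\le C\xi^j$ on $B$ for $1\le j\le r$.

For $0\le k\le r-1$, let $V_k$ be the primitive of $z^kw$ vanishing at $0$. Expand $w$ to order $r-1$. This shows that $V_k$ is a polynomial of degree at most $2r-1$ with bounded coefficients, up to an error $O(\xi^r)$ in $C^{r+1}(B)$. Lemma 5.1 gives
$$\|\partial V_k-z^kwZ\|_r\le C\xi^{r-1}. \tag{8}$$
In particular, $\|\partial V_0-1\|_r\le C\sqrt\xi$.

We have $\partial_nY_n=\ell'\omega_n(x_0)\,\partial V_0$, which is thus positive. Furthermore,
$$\ell'\omega_{n+1}=\frac{w}{\partial V_0}=1+O(\sqrt\lambda)\qquad\text{in }C^r[-1,1].$$
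Since $x_0$ is arbitrary, $\omega_{n+1}$ is adapted to $U_{n+1}$.

Finally, $\Pi v=\partial V/\partial V_0$, where $V$ is the primitive of $vw$ vanishing at $0$. The first estimate follows from $\|V\|_{r,B}\le C\|v\|_{r-1,B}$. The second follows from (8). $\square$

By induction, all the $\omega_n$ are well defined and regular, and they are adapted for $n\ge1$.

### 5.3. Effect of one correction on the defect

Put $\varepsilon_n=\varepsilon(\omega_n,U_n)$. This number is finite, since $\ell_n$ has a positive minimum. In the following statement, derivatives are taken in $x$. We denote by $\operatorname{osc}_n(x_0)$ the oscillation of $D^{r-1}\eta_n$ on the interval $|x-x_0|\le L\ell_{n+1}(x_0)$.

**Lemma 5.3.** *If $\lambda$ is small enough, then at every point*
$$|D^j\eta_{n+1}|\le C\,(\lambda\varepsilon_n+\operatorname{osc}_n)\,\ell_{n+1}^{\,r-1-j}\quad(0\le j\le r-1), \tag{9}$$
$$|D^r\pi_n|\le C\,\varepsilon_n/\ell_{n+1}. \tag{10}$$

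**Proof.** By (1) and the regularity of $\omega_n$, we have $|D^j\eta_n|\le C\ell_n^{-j}$ for $1\le j\le r-1$. We combine this with the definition of $\varepsilon_n$, and pass to the coordinate $z$ at $x_0$. With $A=\min(1,\varepsilon_n\ell^{r-1})$, we obtain on $B$
$$|D^j\eta_n|\le CA\xi^j\qquad(1\le j\le r-1).$$
Since $A\le1$, the function $v=e^{\eta_n-\eta_n(0)}$ satisfies the same inequalities. Put
$$\Theta=\operatorname*{osc}_B\,(D^{r-1}\eta_n)+A\xi^r .$$
Then $\Theta\le CA\xi^{r-1}\le C\lambda$.

The derivative $D^{r-1}v$ is the sum of $v\,D^{r-1}\eta_n$ and of a $C^1$ function whose derivative is $O(A\xi^r)$. Its oscillation on $B$ is therefore at most $C\Theta$. So the Taylor polynomial $p=1+\sum_{k=1}^{r-1}c_kz^k$ of $v$ satisfies
$$|c_k|\le CA\xi^k,\qquad\|v-p\|_{r-1,B}\le C\Theta .$$
By Lemma 5.2 and $\Pi1=1$,
$$\|\Pi v-p\|_r\le\|\Pi(v-p)\|_r+\sum_k|c_k|\,\|\Pi(z^k)-z^k\|_r\le C\Theta+CA\xi\cdot\xi^{r-1}\le C\Theta .$$

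In particular, $v$ is $O(\lambda)$-close to $1$ in $C^{r-1}$, and $p$ and $\Pi v$ are $O(\lambda)$-close to $1$ in $C^r$. We may therefore take logarithms. By (6),
$$\|\eta_{n+1}\|_{r-1}=\|\log v-\log\Pi v\|_{r-1}\le C\Theta,$$
$$|D^r\pi_n(0)|\le|D^r\log p(0)|+C\Theta\le CA\xi^{r-1}.$$

It remains to return to the variable $x$. We have $A\xi^{r-1}\le\varepsilon_n\ell'^{\,r-1}$ and $\Theta\le\ell'^{\,r-1}(\operatorname{osc}_n(x_0)+\lambda\varepsilon_n)$. This gives (9) and (10) at $x_0$. $\square$

### 5.4. Proof of Theorem 3.1

We have to estimate $\operatorname{osc}_n$. By (6),
$$\eta_n=\log D\gamma-\sum_{k<n}\pi_k .$$
Let $\varpi_n$ be the largest oscillation of the functions $D^{r-1}\log D\gamma$, for $\gamma$ a generator, on an interval of length $2L\lambda^{n+1}$. By uniform continuity, $\varpi_n\to0$.

Let $k<n$. On the interval $|x-x_0|\le L\ell_{n+1}(x_0)$ we have $\ell_{k+1}\ge\ell_{k+1}(x_0)/2$. By (10), the oscillation of $D^{r-1}\pi_k$ on that interval is at most
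$$C\varepsilon_k\,\frac{\ell_{n+1}(x_0)}{\ell_{k+1}(x_0)}\le C\lambda^{n-k}\varepsilon_k .$$
We insert these bounds in (9) and take the maximum over the generators. This gives a constant $C_0$, independent of $\lambda$ and $n$, such that
$$\varepsilon_{n+1}\le C_0\Big(\varpi_n+\lambda\varepsilon_n+\sum_{k<n}\lambda^{n-k}\varepsilon_k\Big). \tag{11}$$

Now fix $\lambda\le\frac12$ small enough for the preceding lemmas, and such that $3C_0\lambda\le\frac12$. Then (11) gives
$$\varepsilon_{n+1}\le C_0\varpi_n+\tfrac12\max_{k\le n}\varepsilon_k,$$
so the sequence $\varepsilon_n$ is bounded. Taking upper limits in (11), we get $\limsup\varepsilon_n\le\frac12\limsup\varepsilon_n$. Hence $\varepsilon_n\to0$. This proves Theorem 3.1, and with it Theorem 1.1. $\square$

## References

[Be] M. Benhenda, *Circle diffeomorphisms: quasi-reducibility and commuting diffeomorphisms*, Nonlinearity 25 (2012).

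[BE] C. Bonatti, H. Eynard-Bontemps, *Connectedness of the space of smooth actions of $\mathbb Z^n$ on the interval*, arXiv:1209.1601.

[BG] C. Bonatti, N. Guelman, *Smooth conjugacy classes of circle diffeomorphisms with irrational rotation number*, arXiv:1207.2508.

[EN] H. Eynard-Bontemps, A. Navas, *The space of $C^{1+ac}$ actions of $\mathbb Z^d$ on a one-dimensional manifold is path-connected*, arXiv:2306.17731.

[FKh] B. Fayad, K. Khanin, *Smooth linearization of commuting circle diffeomorphisms*, Ann. of Math. 170 (2009).

[He] M. Herman, *Sur la conjugaison différentiable des difféomorphismes du cercle à des rotations*, Publ. Math. IHÉS 49 (1979).

[HH] G. Hector, U. Hirsch, *Introduction to the geometry of foliations, Part B*, Vieweg (1983).

[KMST] S.-h. Kim, N. Matte Bon, M. de la Salle, M. Triestino, *Subexponential growth and $C^1$ actions on one-manifolds*, arXiv:2410.02614.

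[Mo] J. Moser, *On commuting circle mappings and simultaneous Diophantine approximations*, Math. Z. 205 (1990).

[Na] A. Navas, *Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$*, Compos. Math. 150 (2014); arXiv:1208.4815.

[Sa] R. Sacksteder, *Foliations and pseudogroups*, Amer. J. Math. 87 (1965).

[Th] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes (1979).

[Ti] D. Tischler, *On fibering certain foliated manifolds over $S^1$*, Topology 9 (1970).

[Yo1] J.-C. Yoccoz, *Conjugaison différentiable des difféomorphismes du cercle dont le nombre de rotation vérifie une condition diophantienne*, Ann. Sci. École Norm. Sup. 17 (1984).

[Yo2] J.-C. Yoccoz, *Centralisateurs et conjugaison différentiable des difféomorphismes du cercle*, Astérisque 231 (1995).
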